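\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\pd}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}

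\begin{document}

\title{Schr\"odinger Flow Near Harmonic Maps of Any Degree:\\
Soliton Resolution Without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Schr\"odinger maps from $\R^2$ to $\Sp^2$ of arbitrary non-zero degree, with energy close to the least possible in that degree, and with no symmetry. We prove a space-time bound which holds up to the blow up time, and deduce soliton resolution. A solution blows up if and only if harmonic maps bubble off, and the energy lost is exactly that of the bubbles. A global solution splits into harmonic maps and free radiation.
\end{abstract}

\tableofcontents

\section{Introduction and main result}

The Schr\"odinger flow of maps $u(t,\cdot):\R^2\to\Sp^2\subset\R^3$ is
\begin{equation}\label{SM}
u_t=u\times\Delta u,\qquad u(0)=u_0 .
\end{equation}
It conserves the scale invariant energy and the degree,
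\[
\sE(u)=\frac12\int|\nabla u|^2dx,\qquad
\deg u=\frac1{4\pi}\int b\,dx,\qquad b:=u\cdot(\pd_1u\times\pd_2u).
\]
These are related by
\begin{equation}\label{bog}
\sE(u)=4\pi\deg u+\frac12\int|p|^2dx,\qquad p=p[u]:=\pd_1u+u\times\pd_2u .
\end{equation}
We call a finite energy map with $p=0$ \emph{holomorphic}. These are the harmonic maps of non-negative degree. In a stereographic coordinate they are the rational functions.

Gustafson, Kang and Tsai \cite{GKT1} studied $m$-equivariant solutions with energy close to $4\pi m$. They showed that these stay near the equivariant harmonic maps, and blow up exactly when the length scale of the nearest one degenerates. Within the equivariant class, harmonic maps are asymptotically stable for $m\ge3$ \cite{GKT2,GNT}. For $m=2$, nearby solutions are global and obey uniform dispersive bounds \cite{BPT}. For $m=1$ there is instability \cite{BT} and finite time blow up \cite{MRR,Pe,JXYZ}. Equivariant bubble towers are constructed in \cite{Yin}, where the soliton resolution conjecture is also discussed.

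Without symmetry, regular solutions exist locally \cite{SSB}, and globally if the energy is small \cite{BIKT}. Continuation criteria for energy below $4\pi$ are proved in \cite{DS,CH1}. That range contains only maps of degree zero.

Dropping equivariance changes the geometry of the problem. The equivariant harmonic maps have one non-compact parameter. A general map of degree $m$ and energy near $4\pi m$ may consist of up to $m$ bubbles with unrelated positions and sizes. Under the flow these can move, merge and split, and radiation can travel from one to another.

Define the length scale of a solution by
\[
s(t):=\sup\Big\{r>0:\ \frac12\int_{B(x,r)}|\nabla u(t)|^2\le\pi\ \text{ for all }x\Big\}.
\]
We write $\nm{u}_{\dot H^k}=\nm{\nabla^ku}_{L^2}$. The main result is the following.

\begin{theorem}\label{main}
For each integer $m\ge1$ there are $\delta_0,C>0$ with the following property. Let $0<T\le\infty$, and let $u$ solve \eqref{SM} with $\nabla u\in C([0,T);H^3)$, $\deg u_0=m$ and
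\[
\delta^2:=\sE(u_0)-4\pi m<\delta_0^2 .
\]
\begin{itemize}
\item[(a)] We have
\begin{equation}\label{ST}
\int_0^T\!\!\int_{\R^2}|\nabla u|^2\,|p|^2\,dx\,dt\le C\delta^2 .
\end{equation}
\item[(b)] If $T<\infty$, there is a map $u_*:\R^2\to\Sp^2$ of degree $m_*\in\{0,\dots,m\}$, with $\sE(u_*)=4\pi m_*+\delta^2$, and there are holomorphic maps $Q_1(t),\dots,Q_m(t)$ of total degree $m-m_*$, such that
\[
\Big\|u(t)-u_*-\sum_jQ_j(t)\Big\|_{\dot H^1}\to0\qquad(t\to T).
\]
\item[(c)] Let $T<\infty$. If $m_*=m$, then $\sup_t\nm{u(t)}_{\dot H^2}<\infty$ and $\inf_t s(t)>0$. If $m_*<m$, then as $t\to T$,
\[
s(t)=o(\sqrt{T-t}),\qquad \sqrt{T-t}\,\nm{u(t)}_{\dot H^2}\to\infty ,
\]
and $\frac12|\nabla u(t)|^2$ converges weakly to $\frac12|\nabla u_*|^2$ plus finitely many point masses, each an integer multiple of $4\pi$.
\item[(d)] If $T=\infty$, there are $v_+\in\dot H^1(\R^2;\C^3)$, rotations $O(t)\in SO(3)$, and holomorphic maps $Q_1(t),\dots,Q_m(t)$ of total degree $m$, such that
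\[
\Big\|u(t)-O(t)\Re\big(e^{it\Delta}v_+\big)-\sum_jQ_j(t)\Big\|_{\dot H^1}\to0\qquad(t\to\infty).
\]
\end{itemize}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Part (c) is the blow up criterion of \cite{GKT1} with no symmetry assumption. Parts (a), (b) and (d) have no counterpart there. The closest precedent for (a) is the uniform bound of \cite{BPT} for $2$-equivariant maps. For wave maps with energy just above that of the degree one harmonic map, an analogue of (b) is proved in \cite{DJKM}.
\item Some $Q_j(t)$ may be constant. Any sequence of times tending to $T$ has a subsequence along which they can be taken to be translates and dilates of fixed maps. In general a map of almost minimal energy is not close to a single rational map; see \cite{Ru}, which contains the sharp fixed-time estimate.
\item The rotations $O(t)$ appear because $u_0$ is not assumed to have a limit at infinity. Negative degrees follow by reflection.
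\item We use a compactness argument, so $\delta_0$ is not explicit, and it may depend on $m$. We prove nothing for large $\delta$. In degree zero there are non-scattering solutions with energy below $4\pi$ \cite{CH2,Wei}.
\end{enumerate}
\end{remark}

The heart of the paper is a local energy decay estimate which is uniform over all configurations of moving bubbles. We use no modulation parameters. Waves of positive time frequency are controlled by a monotone weight which vanishes on every ray aimed at a bubble. The remaining time frequencies are controlled, at all scales together, by the positivity of $b$.

Several tools are borrowed. The gauge is a version of Tao's renormalization for wave maps \cite{Tao}. Bilinear estimates are obtained from interaction functionals, following Planchon and Vega \cite{PV}; see \cite{DS} for their use with Schr\"odinger maps. The reduction of local energy decay to a Rellich type theorem follows the linear theory, as in \cite{MST}. The extraction of bubbles follows Brezis and Coron \cite{BC}.

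Section \ref{sec:maps} locates the bubbles and constructs the gauge. In Section \ref{sec:flow} we state two space-time estimates and deduce Theorem \ref{main}. The estimates are proved in Sections \ref{sec:disp} and \ref{sec:led}. Four technical lemmas are postponed to Section \ref{sec:lemmas}.

\medskip\noindent{\bf Remark on notation:} implicit constants may depend on $m$, and $\delta_0$ is decreased as needed. The letters $k,k',\nu$ run over $2^{\mathbb Z}$, as does $r$ in sums. The $P_k$ are Littlewood--Paley projections in $x$. We write $(f)_{x,r}$ for the mean over $B(x,r)$, $M$ for the uncentered maximal function, $M_{3/2}f=(M|f|^{3/2})^{2/3}$, and $\cI f=|x|^{-1}*f$. The norm $\nm{\cdot}_a$ is that of $L^a$ in space-time.

\section{Maps with almost minimal energy}\label{sec:maps}

Let $u$ be as in Theorem \ref{main}, so that $\nm{p(t)}_{L^2}^2=2\delta^2$. Direct computation gives
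\begin{equation}\label{id}
|\nabla u|^2=2b+|p|^2,\quad
\Delta u=\pd_1p-\pd_2(u\times p)-2\pd_1u\times\pd_2u,\quad
u_t=\pd_1(u\times p)+\pd_2p .
\end{equation}
With $\tau_{jl}=\pd_ju\cdot\pd_lu-\frac12\delta_{jl}|\nabla u|^2$, we also have the identity of \cite{PT},
\begin{equation}\label{bt}
\pd_tb=\pd_2\pd_l\tau_{1l}-\pd_1\pd_l\tau_{2l},\qquad |\tau|\les|\nabla u||p| .
\end{equation}
Put
\[
q:=(p-iu\times p)/\sqrt2\in\C^3,\qquad \mu:=M_{3/2}|\nabla u|,\qquad
\omega(x,r):=\big(|u-(u)_{x,r}|^3\big)_{x,r}^{1/3}.
\]
Then $\nm{\mu(t)}_{L^2}\les1$, and by the Sobolev--Poincar\'e inequality
\begin{equation}\label{om}
\omega(x,r)\les\min\Big(1,\ r\inf_{B(x,4r)}\mu\Big).
\end{equation}
Let $[f]_r(x)$ be the supremum of $|\int Kf|$ over $K$ supported in $B(x,r)$ with $\int K=0$ and $|\nabla K|\le r^{-3}$. The square function $Sf=(\int_0^\infty[f]_r^2\,dr/r)^{1/2}$ is bounded on $L^a(\R^2)$ for $1<a<\infty$ \cite{Wi}.

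\subsection{Location of the bubbles}

Let $\e>0$ be a small absolute constant.

\begin{lemma}\label{lem:Z}
There is a set $Z(t)=\{z_j(t)\}$ of at least two and at most $C$ distinct points, with
\[
|z_j(t)-z_j(t')|\le2\delta^{1/4}|t-t'|^{1/2},
\]
such that the following holds. Let $\ell(x,r)$ be the diameter of $Z(t)\cap B(x,2r)$, or $0$ if this set is empty. Then the integral of $|\nabla u|^2$ over $B(x,r)$, with a suitable square of side $\ell(x,r)$ removed, is at most $8\e^2$. Moreover, if two points of $Z(t)$ are at distance $d$, then the integral of $|\nabla u|^2$ over some strip of width $d$ is at least $\e^2/2$.
\end{lemma}

\begin{proof}
Let $H(t,\sigma)=\int_{x_1<\sigma}|\nabla u|^2$. Test \eqref{bt} with a function of $x_1$ which falls from $1$ to $0$ over a length $l=\delta^{1/4}|t-t'|^{1/2}$. By \eqref{id},
\[
H(t',\sigma-l)\le H(t,\sigma)+C\delta^{1/2}.
\]
For each integer $n\ge1$ with $(n+\frac14)\e^2<2\sE$, choose $\sigma_n^\pm(t)$ with $H(t,\sigma^\pm_n)=(n\pm\frac14)\e^2$, and set
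\[
\sigma_n(t')=\sup_t\big(\sigma_n^-(t)-\delta^{1/4}|t-t'|^{1/2}\big).
\]
Then $\sigma_n^-\le\sigma_n\le\sigma_n^+$, and $\sigma_n$ has $C^{1/2}$ seminorm at most $\delta^{1/4}$. The lines $x_1=\sigma_n(t)$ cut the plane into strips and two half planes. Each piece carries at most $2\e^2$, and each strip at least $\e^2/2$. Do the same in $x_2$, and let $Z(t)$ be the vertices of the resulting grid. A square with sides parallel to the axes, with the convex hull of the vertices in it removed, is covered by four pieces. Apply this to the square circumscribed about $B(x,r)$.
\end{proof}

Let $\rho(t,x)>0$ be the distance from $x$ to the \emph{second} nearest point of $Z(t)$. It is $1$-Lipschitz in $x$, and has the same H\"older bound in $t$ as the $z_j$. Also
\begin{equation}\label{rho}
\rho\ge\dist(\cdot,Z),\qquad (r/\rho)_{x,r}\les1,\qquad \int_{B(x,\rho(x)/2)}|\nabla u|^2\le8\e^2 .
\end{equation}
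By \emph{Whitney balls} we mean balls $B(x_i,\rho(x_i)/8)$ covering $\R^2$, such that the $B(x_i,\rho(x_i)/2)$ have bounded overlap.

\begin{lemma}\label{lem:g}
Let $d_r=[q]_r+r(|\nabla u|^2)_{x,r}$. At each time there are $g,g_r\ge0$ with
\[
\nm{g}_{L^4}+\Big\|\Big(\int g_r^2\,\frac{dr}r\Big)^{1/2}\Big\|_{L^4}\les\nm{q}_{L^4},
\]
such that
\begin{gather*}
\mu+\cI|\nabla u|^2+Sq+\sup_rd_r\les\rho^{-1}+g,\qquad d_r\les\rho^{-1}+g_r,\\
\int_0^r(|\nabla u|^2)_{x,r'}\,dr'\les r\rho^{-2}+g\quad\text{for }r\le\rho/2 .
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{id}, $|\nabla u|\le|\mathcal Tq|+\cI|\nabla u|^2$ for a Calder\'on--Zygmund operator $\mathcal T$. For a constant $C_1$, write $|\nabla u|=f+g_0$ with $f=\min(|\nabla u|,C_1/\rho)$. Then $|\nabla u|^2\le f^2+2g_0|\nabla u|$. Let $B=B(x,\rho(x)/8)$. We have $\cI(\one_Bf^2)\le C\nm{f}_{L^\infty(B)}\nm{f}_{L^2(B)}$, so with $C$ absolute,
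\[
\cI|\nabla u|^2(x)\le C(\sE+\e C_1)\rho^{-1}+2\,\cI(\one_Bg_0|\nabla u|)(x).
\]
Take $C_1=2C\sE$. Then $g_0\le|\mathcal Tq|+2\cI(\one_Bg_0|\nabla u|)$. Apply the bound $\cI:L^{4/3}\to L^4$ on Whitney balls, together with \eqref{rho}. The last term then has $L^4$ norm at most $C\e\nm{g_0}_{L^4}$, and so $\nm{g_0}_{L^4}\les\nm{q}_{L^4}$. Set
\[
g=Sq+M_{3/2}g_0+\cI(g_0|\nabla u|),\qquad g_r=[q]_r+r(g_0|\nabla u|)_{x,r}.
\]
The claims follow, using the energy bound on balls of radius $\gtrsim\rho$, and the splitting of $|\nabla u|$ on smaller ones.
\end{proof}

\subsection{The gauge}

For $v\in\R^3$ depending on some variables, let $\Omega_\beta[v]=v\,\pd_\beta v^T-\pd_\beta v\,v^T$. The connection $\pd+\Omega[u]$ is the covariant derivative on tangent fields, and makes $u$ parallel. Let $u_r=\varphi_r*u$, where $\varphi$ is a radial mollifier supported in the unit ball.

\begin{lemma}\label{lem:gauge}
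There are $U(r)=U(t,x;r)\in SO(3)$ such that, for $\beta\in\{t,1,2\}$,
\[
A_\beta(r):=U^{-1}(\pd_\beta U+\Omega_\beta[u_r]U)=\int_r^\infty a_\beta(r')\frac{dr'}{r'} .
\]
The spatial part splits as $a=a^q+a^b$, and for $j\ge0$,
\begin{gather}
|\nabla^ja|\les r^{-1-j}\omega^2,\qquad
|\nabla^ja^q|\les r^{-j}[q]_r\,\omega,\qquad
|\nabla^ja^b|\les r^{1-j}(|\nabla u|^2)_{x,r}\,\omega,\label{abd}\\
|a_t|\les|\pd_ru_r|\,[q]_r,\qquad |\nabla^jU(r)|\les r^{-j},\qquad
|\pd_tU(r)|+r^{1+j}|\pd_t\nabla^jA(r)|\les\delta r^{-2}.\label{tbd}
\end{gather}
The limits $U,A_\beta$ as $r\to0$ exist, and $|A(r)|+|A|+|\nabla U|\les\mu$, $\nm{U-U(r)}_{L^2}\les r$.
\end{lemma}

\begin{proof}
Regard $\Omega[u_r]$ as a connection in the variables $(r,t,x)$. Its curvature $F_{r\beta}$ is bilinear in $(\pd_ru_r,\pd_\beta u_r)$, with coefficients polynomial in $u_r$. Solve $\pd_rU+\Omega_rU=0$ with $U(R)=\mathrm{Id}$. Then $\pd_rA_\beta=U^{-1}F_{r\beta}U$, and we put $a_\beta=-rU^{-1}F_{r\beta}U$.

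Derivatives of $u_r$ in $(r,x)$ of order $j\ge1$ are $O(r^{-j}\omega)$. By \eqref{id}, derivatives of $\pd_tu_r$ of order $j$ are $O(r^{-1-j}[q]_r)$, and $[q]_r\les\delta/r$. Since $\pd_\beta U=UA_\beta-\Omega_\beta U$, induction on $j$ gives \eqref{tbd} and the first bound in \eqref{abd}, uniformly in $R$. Let $R\to\infty$ along a subsequence.

Since $\varphi$ is radial, $x\varphi=\nabla\tilde\varphi$ with $\tilde\varphi$ supported in the unit ball. Hence $r\pd_ru_r=-r^2\tilde\varphi_r*\Delta u$. The two parts of $\Delta u$ in \eqref{id} give $a^q$ and $a^b$. Since $\nabla u,\Delta u$ are bounded, $\nabla^j a=O(r^{2-j})$ and $a_t=O(r^2)$ as $r\to0$, so the limits exist. The last bounds follow from \eqref{om} and $\nm{\pd_ru_r}_{L^2}\les1$.
\end{proof}

Let $D_\beta=\pd_\beta+A_\beta$, $D_\pm=D_1\pm iD_2$, and
\[
w:=U^{-1}q .
\]
The map $\xi\mapsto U^{-1}(\xi-iu\times\xi)/\sqrt2$ turns $u\times$ into $i$, and covariant derivatives into $D_\beta$. It sends $p$ to $w$ and $u_t$ to $iD_-w$. On its range $[D_1,D_2]=-ib$. Differentiating \eqref{SM} therefore gives
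\begin{equation}\label{weq}
iD_tw+D_+D_-w=0,\qquad\text{equivalently}\qquad iD_tw+D_jD_jw=bw .
\end{equation}

The next lemma bounds the connection by a part quadratic in $w$ and a part attached to $Z$.

\begin{lemma}\label{lem:W}
We have
\[
\sum_{r\ge1/k}\frac{\omega(x,r)^2}{r}\les W+W_k^0,\qquad
\sum_{r\ge1/k}\frac{\omega(x,r)^2}{r^2}\les kW+k^2\br{k\rho}^{-3/2}.
\]
Here $W=\sum_\nu\nu^{-1}\Psi_\nu*|P_\nu w|^2$, with fixed kernels $\Psi_\nu\ge0$ bounded in $L^1$, and
\[
W_k^0=\sum_{z,z'\in Z}\ \sum_{i\ge0}2^{-i/3}\lambda_i^{-1}\one_{|x-z|\le\lambda_i},\qquad
\lambda_i=2^i|z-z'|+4^i/k .
\]
\end{lemma}

\begin{proof}
Rescale $B(x,r)$ to the unit ball $B$, and let $\bar u$ be the mean of $u$ there. By \eqref{id}, $\Delta u=\dv(Y+Y')$, where the components of $Y$ are $p,-u\times p$, and $|Y'|\les|u-\bar u||\nabla u|$. Lemma \ref{lem:Z} gives
\[
\nm{Y'}_{L^{6/5}(B)}\le C\e\,\omega+C_m\ell^{2/3}.
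\]
Since $\nm{\nabla U}_{L^2}\les1$, multiplication by $U$ is bounded on $W^{1,3/2}\subset H^{2/3}$. So for a cutoff $\chi$ supported in $B$ and equal to $1$ on $\frac12B$, duality gives
\[
\nm{\chi Y}_{W^{-1,3}}\les\sum_\nu\br{\nu}^{-2/3}\nm{\br{x}^{-2}P_\nu w}_{L^2}.
\]
These two norms control $u'=\Delta^{-1}\dv(\chi Y+\chi Y')$ in $L^3(B)$, and $u-u'$ is harmonic in $\frac12B$. Scaling back, we obtain for $0<\vartheta<1/4$,
\[
\omega(x,\vartheta r)\le(C\vartheta+C_\vartheta\e)\,\omega(x,r)+C_{\vartheta,m}\,y(r),\qquad y(r)=n(r)+(\ell(x,r)/r)^{2/3},
\]
where $n(r)=r\sum_\nu\br{\nu r}^{-2/3}(\Phi_r*|P_\nu w|^2)^{1/2}$ and $\Phi_r=r^{-2}\br{x/r}^{-4}$. Choose a dyadic $\vartheta$, and then $\e$, so that the first coefficient is at most $\vartheta^{3/4}$. As $\omega$ is bounded, iteration gives
\[
\omega(x,r)\les\sum_{r'\ge r}(r/r')^{3/4}y(r').
\]
The two sums in the lemma are thus bounded, respectively, by
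\[
\sum_{r\ge1/k}r^{-1}y(r)^2,\qquad \Big(\sum_{r\ge1/k}(kr)^{1/4}r^{-1}y(r)\Big)^2 .
\]
By Cauchy--Schwarz, $\sum_rr^{-1}n(r)^2\les W$ with $\Psi_\nu=\sum_r\min(\nu r,1/\nu r)^{1/6}\Phi_r$. So $n$ contributes $W$ and $kW$. Since $\ell(x,r)=0$ for $2r<\rho$, the contribution of $\ell$ to the second sum is $O(k^2\br{k\rho}^{-3/2})$. Its contribution to the first is bounded by
\[
\sum_{z,z'}\sum_{i\ge0}2^{-4i/3}(2^i\lambda)^{-1}\one_{|x-z|\le2^i\lambda},\qquad\lambda=|z-z'|+1/k .
\]
Finally $2^i\lambda\le\lambda_i\le4^i\lambda$.
\end{proof}

\section{Blow up vs.\ scattering}\label{sec:flow}

Fix a compact interval $I\subset[0,T)$ and a number $\eta$ with $\delta\les\eta\le1$. On $I\times\R^2$ define
\begin{align*}
\nm{f}_{X_k}^2={}&\nm{f}_{L^\infty L^2}^2+\nm{f}_4^2+\sup_{r>0,\,y}\frac kr\iint_{\rho\le r}|f(t,x+y)|^2dx\,dt\\
&+\eta^{-2}\sum_\nu\sup_y\frac k\nu\iint|P_\nu w(t,x)|^2|f(t,x+y)|^2dx\,dt,
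\end{align*}
and $\nm{f}_X^2=\sum_k\nm{P_kf}_{X_k}^2$. The norm $X_k$ is monotone in $|f|$ and translation invariant. Hence convolution with an $L^1$ kernel is bounded on it. By Bernstein's inequality,
\begin{equation}\label{bern}
\nm{f}_{X_k}\les\nm{f}_{L^\infty L^2}+k\nm{f}_2\qquad\text{if $\hat f$ is supported in }|\xi|\les k .
\end{equation}
The local energy norm is
\[
\nm{f}_L=\inf_{f=f_1+f_2}\big(\nm{\nabla f_1}_2+\nm{\mu f_1}_2+\nm{f_2/\rho}_2+\nm{\mu f_2}_2\big).
\]
Our bootstrap hypothesis is
\begin{equation}\label{H}
\nm{w}_X+\nm{w}_L\le\eta .
\end{equation}
Call $f\in C(I;H^2)\cap C^1(I;L^2)$ \emph{admissible} if $|(iD_t+D_jD_j)f|\les|\nabla u|^2|f|$. By \eqref{weq}, $w$ is admissible. So is $iD_-w$, which represents $u_t$, as one sees by differentiating \eqref{SM} in $t$. By \eqref{bern}, admissible functions have finite $X$ norm.

\begin{proposition}\label{prop:disp}
If \eqref{H} holds with $\eta$ small, then $\nm{f}_X\les\nm{f}_L+\nm{f}_{L^\infty L^2}$ for all admissible $f$.
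\end{proposition}

\begin{proposition}\label{prop:led}
If \eqref{H} holds with $\eta$ small, then $\nm{w}_L\les\delta$.
\end{proposition}

\begin{lemma}\label{lem:asym}
Suppose \eqref{H} holds, with $\eta$ small, on every $I$. If $T<\infty$, then $\{w(t)\}$ is precompact in $L^2$. If $T=\infty$, then $e^{-it\Delta}w(t)$ converges in $L^2$ as $t\to\infty$.
\end{lemma}

The constants and the required smallness depend only on $m$. We first deduce the theorem from these statements.

\begin{proof}[Proof of Theorem \ref{main}]
\step{Step 1: the space-time bound.}
Fix a small $\eta$ and let $\delta_0\ll\eta$. The left side of \eqref{H} on $[0,t_1]$ is continuous in $t_1$, by \eqref{bern} and the regularity of $w$. It is $O(\delta)$ at $t_1=0$. While it is at most $\eta$, the two propositions show that it is $O(\delta)$. So it is $O(\delta)$ for all $t_1<T$. Since $\nm{\mu w}_2\le\nm{w}_L$, this proves (a).

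\step{Step 2: proof of (b).}
By \eqref{id}, $u_t$ is bounded in $H^{-1}$. So as $t\to T$, we have $u(t)\to u_*$ in $L^2_{\rm loc}$, $\nabla u(t)\rightharpoonup\nabla u_*$, and $p(t)\rightharpoonup p[u_*]$. The $U(t)$ are bounded, and precompact in $L^2_{\rm loc}$. By Lemma \ref{lem:asym}, $q=Uw$ is precompact in $L^2$. Hence
\begin{equation}\label{strong}
p(t)\to p[u_*]\quad\text{in }L^2 .
\end{equation}
Now \eqref{bog} gives $\sE(u_*)=4\pi m_*+\delta^2$ with $m_*=\deg u_*$. Lemma \ref{lem:bubbles} gives the decomposition along a subsequence of any $t_n\to T$. Comparing energies, the total degree of the bubbles is $m-m_*$. In particular $m_*$ is an integer in $[0,m]$. As the sequence was arbitrary, (b) follows.

\step{Step 3: proof of (c).}
By \eqref{id}, \eqref{bt} and \eqref{strong}, the measures $|\nabla u(t)|^2dx$ are tight and converge weakly. So in Step 2 the bubbles have bounded centers and scales tending to zero. The limit measure therefore has the stated form.

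Suppose $m_*<m$, and let $x_0$ be an atom. Let $\chi$ be a cutoff to $B(x_0,r)$, with $r=\gamma\sqrt{T-t}$ and $\gamma>0$ fixed. By \eqref{bt} and \eqref{ST}, the variation of $\int\chi b$ over $[t,T)$ is at most $C\gamma^{-1}\nm{\tau}_{L^2([t,T)\times\R^2)}$, which tends to $0$. Thus $\int\chi b(t)\ge3\pi$, and so $s(t)\le r$, for $t$ near $T$. Also, for all $t$,
\[
1\les s(t)\nm{\nabla u}_{L^4}^2\les s(t)\nm{u}_{\dot H^2}.
\]
This proves the claims when $m_*<m$.

Suppose $m_*=m$. Then $\nabla u(t)$ converges in $L^2$, so thin strips carry uniformly small energy. By Lemma \ref{lem:Z}, $\rho\ge\rho_0>0$ on $[0,T)\times\R^2$. Let $f=iD_-w$, so that $|f|=|u_t|$. On any $I$, Lemma \ref{lem:g} gives
\[
\nm{f}_L\les\rho_0^{-1}|I|^{1/2}\nm{f}_{L^\infty L^2}+\delta\nm{f}_4 .
\]
By Proposition \ref{prop:disp}, $\nm{\mu f}_2\les(\rho_0^{-1}|I|^{1/2}+\delta)\nm{f}_{L^\infty L^2}$. The variation of $\nm{f(t)}_{L^2}^2$ over $I$ is $O(\nm{\mu f}_2^2)$. So $\nm{u_t}_{L^2}$ at most doubles on intervals of a fixed length, and is bounded on $[0,T)$. Finally $|\Delta u|\le|u_t|+|\nabla u|^2$, and by \eqref{rho} and the local Ladyzhenskaya inequality,
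\[
\nm{\nabla u}_{L^4}^4\le C\e^2\big(\nm{u}_{\dot H^2}^2+\rho_0^{-2}\sE\big).
\]
Hence $\nm{u}_{\dot H^2}$ is bounded, and $\inf s>0$.

\step{Step 4: proof of (d).}
By Lemma \ref{lem:asym}, $w(t)-e^{it\Delta}w_+\to0$ in $L^2$ for some $w_+$. Lemma \ref{lem:gauge} with $r=t^{2/3}$ shows that $|U(t,\cdot)-U(0,\cdot)|$ has mean $o(1)$ over $B(0,Rt)$, for each $R$. Since $\nabla U(0,\cdot)\in L^2$, there are $O(t)\in SO(3)$ for which the same holds for $|U(0,\cdot)-O(t)|$. Up to an arbitrarily small error in $L^2$, the function $e^{it\Delta}w_+$ is $O(1/t)$ and supported in such a ball. Hence
\[
q(t)-O(t)e^{it\Delta}w_+\to0\quad\text{in }L^2 .
\]
Note that $\pd_1p-\pd_2(u\times p)=\sqrt2\Re(\pd_1-i\pd_2)q$. Put $v_+=\sqrt2\Delta^{-1}(\pd_1-i\pd_2)w_+$. By dispersion, case (ii) of Lemma \ref{lem:bubbles} applies along any $t_n\to\infty$, with $v_n=O(t_n)\Re(e^{it_n\Delta}v_+)$. As $v_n$ has energy $O(\delta^2)$, the bubbles have total degree $m$.
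\end{proof}

\section{The dispersive estimate}\label{sec:disp}

In this section we assume \eqref{H}, and $f$ is admissible. We extend $f$ by zero outside $I$, and freeze $u,U,Z$ there at their endpoint values. Note that $\nm{f}_4\les\nm{f}_X$, and so $\nm{g}_4\les\eta$. Put
\[
c_k=\sum_{k'}\min(k/k',k'/k)^{1/4}\nm{P_{k'}f}_{X_{k'}},\qquad\text{so that}\quad\nm{c}_{\ell^2}\les\nm{f}_X .
\]
For an almost optimal splitting in $\nm{f}_L$, let $H_f=|\nabla f_1|+|f_2|/\rho$. Then $\nm{H_f}_2\les\nm{f}_L$, and
\begin{equation}\label{osc}
[f]_r(x)\les\big(|f-(f)_{x,r}|\big)_{x,r}\les(r+\rho(x))\,(H_f)_{x,r}.
\end{equation}

\subsection{The coefficients}

Let $A^q=\int_0^\infty a^q\,dr/r$ and $h=|\nabla A^q|+|A_t|$. We claim that
\begin{equation}\label{h}
\nm{h}_2\les\eta .
\end{equation}
By \eqref{abd} and \eqref{om}, $\nm{P_k\nabla a^q(r)}_2\les\min(kr,1/kr)\nm{\mu[q]_r}_2$. Hence $\nm{\nabla A^q}_2\les\nm{\mu Sq}_2$. With \eqref{tbd}, this gives
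\[
\nm{h}_2\les\nm{\tilde\mu Sq}_2,\qquad\tilde\mu=\mu+\Big(\int|\pd_ru_r|^2\frac{dr}r\Big)^{1/2}.
\]
Since $|\pd_ru_r|\les\min([\nabla u]_r,d_r)$, we have $\nm{\tilde\mu(t)}_{L^2}\les1$ and $\tilde\mu\les\rho^{-1}+g$. Since $|\nabla U|\les\mu$, we have $\nm{q}_L\les\eta$.

By \eqref{osc} and Hardy's inequality, the part of $Sq$ with $r\ge\rho/8$ is pointwise $O(\nm{H_q(t)}_{L^2})$. Let $S'q$ be the remaining part. Then $S'q_1\les\rho MH_q$, and the $L^2$ bound for $S$ on Whitney balls gives $\nm{S'q_2/\rho}_2\les\nm{q_2/\rho}_2$. Finally $\nm{gSq}_2\les\eta^2$. This proves \eqref{h}.

By \eqref{abd}, $|\nabla(A-A^q)|\les\mu\,\cI|\nabla u|^2$. Lemma \ref{lem:g} now shows that on $\R\times\R^2$,
\begin{equation}\label{feq}
i\pd_tf+\Delta f+2\dv(Af)=G_1+G_2+G_3,\qquad |G_1|\les\rho^{-1}\mu|f|,\quad |G_2|\les(g\mu+h)|f| .
\end{equation}
Here $G_3$ consists of the Dirac masses $\pm if$ at the two ends of $I$. Also
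\begin{equation}\label{G2}
\nm{(g\mu+h)f}_{4/3}\les\eta(\nm{f}_L+\nm{f}_X).
\end{equation}

\subsection{Oscillation on cylinders}

For a cylinder $\cC=(t_0-r^2,t_0+r^2)\times B(x_0,r)$, let
\[
\Lambda(\cC)=\frac1r\iint_\cC\Big(r^{-2}|f-(f)_{x_0,r}|+r^{-1}\mu|f|+(g\mu+h)|f|+|G_3|\Big).
\]
We denote its four terms by $\Lambda_1,\dots,\Lambda_4$. Suppose $\psi$ is supported in $B(x_0,r)$, at distance at least $2\gamma r$ from $Z(t_0)$, and $|\nabla^j\psi|\les_\gamma r^{-2-j}$ for $j\le2$. By \eqref{feq},
\begin{equation}\label{var}
\mathrm{Var}_t\int f\psi\,dx\les_\gamma r^{-1}\Lambda(\cC)
\end{equation}
on the interval $|t-t_0|<\gamma^2r^2$. If $2\delta^{1/4}\le\gamma$, this holds on $|t-t_0|<r^2$. Since $Z$ has a bounded number of points, there is such a function $\psi_0$ with $\int\psi_0=1$ and $\gamma\gtrsim1$.

\begin{lemma}\label{lem:cyl}
Let $R\ge1$. Take any family of cylinders with dyadic radii, bounded overlap at each radius, and $\rho(t_0,x_0)\le Rr$. Then
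\begin{gather*}
\sum\Lambda_1^2\les R^3\nm{f}_L^2,\qquad\sum\Lambda_2^2\les R\nm{f}_L^2,\\
\sum\Lambda_3^2\les R\nm{(g\mu+h)f}_{4/3}^2,\qquad\sum\Lambda_4^2\les R\nm{f}_{L^\infty L^2}^2,
\end{gather*}
and
\begin{equation}\label{parosc}
\sum r^{-2}\inf_{c\in\C^3}\nm{f-c}_{L^2(\cC)}^2\les R(\nm{f}_X^2+\nm{f}_L^2).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{rho} and H\"older's inequality, for $a>1$,
\begin{equation}\label{carl}
(|F|)_{x,r}^a\les\big(|F|^a(\rho/r)^{a-1}\big)_{x,r},\qquad\text{and}\qquad\sum_{r\gtrsim\rho/R}(\rho/r)^{a-1}\les R^{a-1}.
\end{equation}
The same holds for means over cylinders. The first four bounds follow: use $a=4/3$ and $\ell^{4/3}\subset\ell^2$ for $\Lambda_3$, use $a=2$ otherwise, and use \eqref{osc} for $\Lambda_1$.

Next, by Poincar\'e's inequality and the third term of the $X_k$ norm,
\[
\sum_\cC r^{-2}\nm{f-(f)_{x_0,r}}_{L^2(\cC)}^2
\les\sum_r\Big(\sum_k\min(k,r^{-1})\Big(\frac{Rr}k\Big)^{1/2}\nm{P_kf}_{X_k}\Big)^2\les R\nm{f}_X^2 .
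\]
This also bounds $\sum\Lambda_1^2$. Now \eqref{parosc} follows from \eqref{var} for $\psi_0$.
\end{proof}

\subsection{Frequency localization away from the bubbles}

Fix $L\in C_c^\infty(B(0,1))$ with $\int L=0$ and $\hat L\ne0$ on $0<|\xi|\le4$. Let $L_k$ be convolution with $k^2L(k\cdot)$. Let $\chi_k(t,x)$ be smooth at the parabolic scale $1/k$, equal to $0$ for $k\rho\le10$ and to $1$ for $k\rho\ge20$.

We write $\Pi$ for a multiplier with symbol $\pi(\xi/k)$, where $\pi\in C_c^\infty(B(\xi_0,\alpha))$, $\frac12\le|\xi_0|\le2$, and $\alpha\le c_0/2$. Here $c_0$ is the constant of Lemma \ref{lem:flux}. Its direction is $\be=\xi_0/|\xi_0|$. Set
\[
f_{k,\Pi}=\Pi(\chi_kL_kf),\qquad f_k^0=(1-\chi_k)L_kf,\qquad A'=A(r_0/k),
\]
where $r_0=r_0(\alpha)\ge1$ is so large that $|A'|\le\alpha k$. For a fixed finite family of symbols,
\begin{equation}\label{rec}
P_kf=\sum_\Pi\big(f_{k,\Pi}+\Pi f_k^0\big).
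\end{equation}
Define $\nm{G}_{N_k}=\sup\{\iint|G||v|:\nm{v}_{X_k}\le1\}$ and $\nm{G}_{Y_k}=k^{-1}\nm{\br{k\rho}^{3/4}G}_2$. Summing over dyadic values of $k\rho$ gives
\begin{equation}\label{tail}
k\nm{\br{k\rho}^{-3/4}v\,\one_{k\rho\ge R}}_2\les\br{R}^{-1/4}\nm{v}_{X_k}\qquad(R\ge0).
\end{equation}
In particular $\nm{G}_{N_k}\les\nm{G}_{Y_k}$.

\begin{lemma}\label{lem:src}
On $I$ we have $(i\pd_t+\Delta+2A'\cdot\nabla+\dv A')f_{k,\Pi}=G_k'+G_k''$, where for all $R\ge1$,
\[
\Big(\sum_k\nm{G'_k}_{N_k}^2\Big)^{1/2}\les_\pi\eta(\nm{f}_X+\nm{f}_L),\qquad
\Big(\sum_k\nm{G''_k}_{Y_k}^2\Big)^{1/2}\les_\pi R^{3/2}\nm{f}_L+R^{-1/4}\nm{f}_X .
\]
Also $\nm{f_{k,\Pi}}_{X_k}+\nm{f_k^0}_{X_k}\les_\pi c_k$, and $\sum_kk^2\nm{f_k^0}_2^2\les\nm{f}_L^2$.
\end{lemma}

\begin{proof}
Let $F_k=[f]_{1/k}$. Then
\[
F_k\les\sum_{k'\le k}k^{-1}(|\nabla P_{k'}f|)_{x,1/k}+\sum_{k'>k}k\,(|\nabla\Delta^{-1}P_{k'}f|)_{x,1/k}.
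\]
Since $\nm{\cdot}_{X_k}\le\max(1,k/k')^{1/2}\nm{\cdot}_{X_{k'}}$, we get $\nm{F_k}_{X_k}\les c_k$. By \eqref{osc} and \eqref{carl}, $\sum_kk^2\nm{F_k\one_{k\rho\le R}}_2^2\les R^3\nm{f}_L^2$. This proves the last sentence of the lemma.

It also shows that an error bounded by
\begin{equation}\label{type}
\big(kW+k^2\br{k\rho}^{-3/2}\big)F_k
\end{equation}
is acceptable. Indeed $k\iint W|v|^2\les\eta^2\nm{v}_{X_k}^2$, so the first term is $O(\eta^2c_k)$ in $N_k$. The second is estimated in $Y_k$ using \eqref{tail}. The same holds for averages, with rapidly decreasing weights at scale $1/k$, of such products with each factor translated.

Apply $L_k$ to \eqref{feq}, and write $L_k$ also for its kernel. The operator in the lemma, applied to $L_kf$, gives
\begin{multline*}
L_k(G_1+G_2)-2\dv L_k((A-A')f)+(\dv A')L_kf\\
+2\int\nabla L_k(x-y)\cdot(A'(x)-A'(y))f(y)\,dy .
\end{multline*}
Let $B=B(x,1/k)$. By \eqref{abd} and Lemma \ref{lem:W}, $\sup_B|\nabla A'|\les kW+k^2\br{k\rho}^{-3/2}$. So the third term has the form \eqref{type}. The kernel in the last term has integral $-L_k\dv A'$. After subtracting a multiple of $\varphi_{1/k}$, that term has the form \eqref{type}, up to $O(|L_k\dv A'|\,(|f|)_{x,1/k})$.

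Let $\tilde d_k=\int\min(kr,1/kr)\,d_r\,dr/r$, and define $\tilde g_k$ in the same way. By \eqref{abd} with $j=0,2$, and \eqref{om},
\[
k|A-A'|\les\tilde d_k\,\mu,\qquad |L_k\dv A'|\les(\tilde d_k)_{x,1/k}\inf_B\mu,\qquad\tilde d_k\les\rho^{-1}+\tilde g_k .
\]
So where $k\rho\ge10$, the remaining terms are bounded by
\[
\rho^{-1}M(\mu f)+|L_kG_2|+(\tilde g_k\mu|f|)_{x,1/k}+M\tilde g_k\cdot M(\mu f).
\]
The first has $Y_k$ norm $\les\nm{(k\rho)^{-1/4}\one_{k\rho\ge10}M(\mu f)}_2$, which is square summable with bound $\nm{f}_L$. The others are $O(\eta(\nm{f}_X+\nm{f}_L))$ in $\ell^2L^{4/3}$. This follows from \eqref{G2}, Lemma \ref{lem:g}, and the Minkowski, Littlewood--Paley and Fefferman--Stein inequalities.

Commuting with $\chi_k$ produces $O(k^2F_k\one_{k\rho\le20})$. Commuting with $\Pi$ produces averages of products $|\nabla A'|F_k$ with translated factors. Both are acceptable.
\end{proof}

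\subsection{Proofs of Proposition \ref{prop:disp} and Lemma \ref{lem:asym}}

\begin{proof}[Proof of Proposition \ref{prop:disp}]
\step{Step 1: flux through a moving ball.}
Let $v$ solve the equation of Lemma \ref{lem:flux} with source $G$. Put
\[
\mathcal M(v)=\nm{v(\min I)}_{L^2}^2+\iint|v||G|,\qquad\text{so that}\quad\nm{v}_{L^\infty L^2}^2\les\mathcal M(v).
\]
Let $N\ge1$. Suppose $z(t)$ and $\lambda(t)\ge N^2/k$ have $C^{1/2}$ seminorms $O(N\delta^{1/4})$. We claim that
\begin{equation}\label{ball}
k\iint\lambda^{-1}\one_{|x-z|\le\lambda}|v|^2\les\mathcal M(v).
\end{equation}
Mollify $z,\lambda$ at time scale $N^2/k^2$. They change by $O(\delta^{1/4}\lambda)$, and their derivatives become $O(\delta^{1/4}k)$. Take a non-decreasing $\theta\ge0$ with $\theta'$ supported in $[-3,3]$ and $\theta'\ge1$ on $[-2,2]$. Let $\Theta$ be the convolution of $\theta((x-z)\cdot\be/\lambda)$, in the variable $\sigma=x\cdot\be$, with $\alpha k\br{\alpha k\sigma}^{-2}$. Lemma \ref{lem:flux} gives \eqref{ball}.

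This bounds the third term of $\nm{v}_{X_k}^2$ by $\mathcal M(v)$, using Bernstein's inequality when $r<1/k$. With $N=2^i$ it also gives, for all translates of $v$,
\begin{equation}\label{W0}
k\iint W_k^0|v|^2\les\mathcal M(v).
\end{equation}

\step{Step 2: the bilinear term.}
Let $\nu\le ck$ with $c$ small, and decompose $P_\nu w$ by \eqref{rec}. Let $\tilde w$ be a translate of $w_{\nu,\Pi}$. From now on let $\theta=\pi/2+\arctan$. Put
\[
\Theta(t,x)=\int\theta(\nu(x-y)\cdot\be)\,|\tilde w(t,y)|^2dy .
\]
Since $\tilde w$ has frequency $O(\nu)$, we have $\nu^{-1}|\tilde w|^2\les\be\cdot\nabla\Theta$. For the same reason, the identity \eqref{mass} for $\tilde w$ gives
\[
|\pd_t\Theta|\les\nu\,\be\cdot\nabla\Theta+\Theta_0(t),\qquad\nm{\Theta_0}_{L^1}\les\mathcal M(\tilde w).
\]
By Lemma \ref{lem:flux}, $(k/\nu)\iint|\tilde w|^2|v|^2\les\mathcal M(\tilde w)\mathcal M(v)$. Lemma \ref{lem:src} for $w$ gives $\sum_\nu\mathcal M(w_{\nu,\Pi})\les\eta^2$.

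For the other pieces,
\[
\nu^{-1}|\Pi w_\nu^0|^2\les\nm{w_\nu^0}_{L^\infty L^2}^2\,\nu\br{\nu\rho}^{-4},\qquad\sum_\nu\nm{w^0_\nu}_{L^\infty L^2}^2\les\eta^2,
\]
and Step 1 applies. For $\nu>ck$ we use H\"older's inequality in $L^4$. Altogether
\begin{equation}\label{Xv}
\nm{v}_{X_k}^2\les\mathcal M(v)+\nm{v}_4^2 .
\end{equation}

\step{Step 3: the $L^4$ norm.}
We argue by duality. Let $v'$ solve the free Schr\"odinger equation backwards from zero data, with a source of unit $L^{4/3}$ norm and frequencies in $B(k\xi_0,2\alpha k)$. By the Strichartz estimates and \eqref{Xv}, $\mathcal M(v')+\nm{v'}_{X_k}\les1$. Lemma \ref{lem:W} gives $|A'|+k^{-1}|\nabla A'|\les W+W_k^0$. Pairing $v$ with $v'$ and using \eqref{W0}, we find
\[
\nm{v}_4\les\mathcal M(v)^{1/2}+\nm{G}_{N_k}+\eta^2\nm{v}_{X_k}.
\]
With \eqref{Xv}, this yields
\begin{equation}\label{far}
\nm{v}_{X_k}\les\nm{v(\min I)}_{L^2}+\nm{G}_{N_k}.
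\end{equation}

\step{Step 4: the pieces near $Z$.}
By \eqref{bern} and Lemma \ref{lem:src}, it remains to bound $\nm{f_k^0}_{L^\infty L^2}$. Rescale to $k=1$. The support of $f_1^0(t)$ has bounded area, so a pointwise bound is enough. Fix $(t_0,x_0)$ with $\rho\le20$, and let $\cC$ be the unit cylinder centered there.

Multiply $L(x_0-\cdot)$ by a cutoff at scale $\gamma$ which vanishes within $2\gamma$ of $Z(t_0)$. Restore the mean to zero with an $O(\gamma^2)$ multiple of $\psi_0$, and call the result $\psi$. By \eqref{var} and $\int\psi=0$, we have $|\int f(t_0)\psi|\les_\gamma\Lambda(\cC)$. The difference $L(x_0-\cdot)-\psi$ is $O(\gamma^{1/2})$ in $\dot H^{1/2}\cap\dot H^{-1/2}$. Hence
\begin{equation}\label{near}
\nm{f_k^0(t_0)}_{L^2}\les\gamma^{1/2}c_k+C_\gamma\sup\Lambda(\cC),
\end{equation}
the supremum being over cylinders of radius $1/k$ centered at time $t_0$ in $\{k\rho\le20\}$.

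Now sum \eqref{far} and \eqref{near} in $\ell^2$, using Lemmas \ref{lem:cyl} and \ref{lem:src}:
\[
\nm{f}_X\les\big(R^{-1/4}+\gamma^{1/2}+C_\gamma\eta\big)\nm{f}_X+C_{R,\gamma}\big(\nm{f}_L+\nm{f}_{L^\infty L^2}\big).
\]
Choose $R$ large, $\gamma$ small, and then $\eta$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:asym}]
Since $\sum_k\sup_t\nm{P_kw}_{L^2}^2<\infty$, it suffices to treat each piece in \eqref{rec}.

Let $T<\infty$. By Lemma \ref{lem:src} and the dual of \eqref{bern}, $\pd_tw_{k,\Pi}\in L^1([0,T);L^2)$. The $w_k^0(t)$ are bounded in $L^2$ and supported in a fixed ball. So $\{\Pi w^0_k(t)\}$ is precompact.

Let $T=\infty$. Pair $w_{k,\Pi}$ over $[t_1,t_2]$ with a free solution of unit norm, and estimate as in Step 3 and Lemma \ref{lem:src}. Each bound contains a factor which is a convergent space-time integral independent of the free solution, or an average of such integrals over translates. These factors tend to $0$ as $t_1\to\infty$, by dominated convergence. So $e^{-it\Delta}w_{k,\Pi}(t)$ is Cauchy. By Lemma \ref{lem:cyl}, the supremum in \eqref{near} tends to $0$ as $t_0\to\infty$. Since $\gamma$ is arbitrary, $w_k^0(t)\to0$.
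\end{proof}

\section{Local energy decay}\label{sec:led}

We prove Proposition \ref{prop:led} by contradiction. If it fails, there is a sequence of solutions and intervals satisfying \eqref{H}, with $\eta\to0$ and $\delta/\nm{w}_L\to0$. We omit the index, and $o(1)$ and $\limsup$ refer to this sequence. Let $f=w/\nm{w}_L$, extended as in Section \ref{sec:disp}. By Proposition \ref{prop:disp},
\begin{equation}\label{seq}
\nm{f}_L=1,\qquad\nm{f}_X\les1,\qquad\delta+\nm{f}_{L^\infty L^2}+\nm{g}_4+\nm{h}_2=o(1).
\end{equation}

\step{Step 1: waves which miss the bubbles carry no flux.}
Fix a multiplier $\Pi$, with parameters $\alpha,\be$. Put
\[
\Gamma^\pm(t,x)=\min_j\Big(\pm(x-z_j(t))\cdot\be+\frac{c_0}{2\alpha}|(x-z_j(t))\cdot\be^\perp|\Big).
\]
The set $\{\Gamma^+<0\}$ is a union of narrow wedges. It consists of the points from which some $z_j$ is seen approximately in the direction $\be$. We claim that for $\lambda\ge1$,
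\begin{equation}\label{noreturn}
\limsup\sum_kk^2\iint_{\lambda/2\le k\Gamma^\pm\le4\lambda}|\Pi L_kf|^2\les_\pi\lambda^{3/4}.
\end{equation}
Mollify the $z_j$ at time scale $k^{-2}$. This changes $k\Gamma^\pm$ by $o(1)$, and makes $\pd_t\Gamma^\pm=o(k)$. We have $\be\cdot\nabla\Gamma^\pm=\pm1$ and $|\nabla\Gamma^\pm|\le c_0/\alpha$. So Lemma \ref{lem:flux} applies to $f_{k,\Pi}$ with
\[
\Theta=\theta\big(\alpha^2(k\Gamma^\pm-\lambda')\big),\qquad\lambda/2\le\lambda'\le4\lambda .
\]
After summation in $k$, the endpoint terms and the terms with $G'_k$ are $o(1)$. Since $\Gamma^\pm\le\rho/\alpha$, we have $\Theta\les_\alpha1/\lambda$ where $k\rho\le\alpha\lambda/4$. By \eqref{tail}, the terms with $G_k''$ sum to $O(\lambda^{-1/4})$. Integrating in $\lambda'$ gives \eqref{noreturn} for $f_{k,\Pi}$. The pieces $\Pi f_k^0$ contribute $O(1)$, by Lemma \ref{lem:src}.

\step{Step 2: time-frequency windows.}
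Fix $\kappa\in C_c^\infty(\R)$ with mean zero, such that $\hat\kappa(E)=\int e^{iEt}\kappa\,dt\ne0$ for $E\ne0$. Fix $\zeta\in C_c^\infty(\R)$, $\zeta\ne0$, and $R_0\ge1$. Let $J\to\infty$ along the sequence, with $J\delta^{1/4}\to0$.

A \emph{window} is a quadruple $(k,j,t_0,E)$ with $E\in\R$ and $k\rho(t_0,z_j(t_0))\le3R_0$. We give the set of windows the measure $d\mathfrak m=\sum_{k,j}k^2dt_0\,dE$. In a window, rescale so that $k=1$, $t_0=0$, $z_j(t_0)=0$, with $f$ scaled like $\nabla u$. Set
\[
v(x)=J^{-1/2}\int\zeta(t/J)\,e^{iEt}\,(\kappa*_tf)(t,x)\,dt .
\]
The points of $Z$ move by $o(1)$ during the times involved. By Plancherel's theorem in $t$, and \eqref{parosc},
\begin{equation}\label{Y1}
\int\nm{v}_{L^2(B(0,R))}^2\,d\mathfrak m\les R\qquad(R\ge R_0).
\end{equation}
Similarly, \eqref{noreturn} gives, for each fixed $k'$ and each $\Pi$ at frequency $k'$,
\begin{equation}\label{Y2}
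\limsup\int\nm{\Pi L_{k'}v}_{L^2(\lambda\le k'\Gamma^\pm(0,\cdot)\le2\lambda)}^2\,d\mathfrak m\les_{\pi,k'}\lambda^{3/4}.
\end{equation}

Next we show that $v$ nearly solves a stationary equation. Write $D_+D_-=\Delta+2A\cdot\nabla+V[A]$, where $V[A]$ is a sum of terms linear in $\nabla A$ and terms quadratic in $A$. Fix $\psi\in C_c^\infty(\R^2)$, $\gamma>0$, and a dyadic $K\ge4/\gamma$. Let $A^K=A(1/K)$. Consider the windows in which $\psi$ is supported at distance at least $\gamma$ from $Z(0)$. We claim that over these,
\begin{equation}\label{Y3}
\limsup\int\big|\big\langle(\Delta+2A^K\cdot\nabla+V[A^K]+E)\big|_{t=0}\,v,\psi\big\rangle\big|^2d\mathfrak m\les_{\psi,\gamma,R_0}K^{-2}.
\end{equation}
On the support of $\psi$ we have $\rho\ge\gamma/2$. By \eqref{abd}, Lemma \ref{lem:g} and $[q]_r\les\delta/r$,
\[
|A-A^K|+|V[A]-V[A^K]|\les_\gamma(K^{-1}+K\delta)\mu+g\mu+h .
\]
For the quadratic terms we used $|A-A^K|\les\min(\mu,K^{-1}(\rho^{-1}+g)\mu)$. By \eqref{tbd}, $A^K$ and $V[A^K]$ vary by at most some $\e_1=o(1)$ during the times involved. Let $\bar V$ equal $V[A^K]|_{t=0}$ where this exceeds $2\e_1$ in norm, and $0$ elsewhere. By \eqref{abd} and \eqref{om}, $|V[A^K]|\les K^{1/2}\mu^{3/2}$. Hence
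\[
|V[A^K]-\bar V|\les\min(\e_1,|V[A^K]|)\les(K\e_1)^{1/3}\mu .
\]
Now apply $i\pd_t+\Delta+2A^K|_{t=0}\cdot\nabla+\bar V$ to $f$, pair with $\psi$, and convolve with $\kappa$. By \eqref{weq}, the result at time $t$ is bounded by a constant times
\[
o(1)\Lambda_1+(K^{-1}+o(1))\Lambda_2+\Lambda_3+\Lambda_4 ,
\]
evaluated on a cylinder of fixed radius about $(t,z_j(t))$. By Plancherel's theorem, Lemma \ref{lem:cyl} and \eqref{seq}, this contributes $O(K^{-2})+o(1)$ to \eqref{Y3}. The derivative of $\zeta(t/J)$, and the replacement of $\bar V$ by $V[A^K]|_{t=0}$, contribute $o(1)$, as in \eqref{Y1}. This proves \eqref{Y3}.

\step{Step 3: positive time frequencies vanish.}
We claim that for $\psi_1\in C_c(\R^2)$ and $0<E_1<E_2$,
\begin{equation}\label{vanish}
\int_{E_1\le E\le E_2}|\br{v,\psi_1}|^2\,d\mathfrak m=o(1).
\end{equation}
Otherwise the integral is bounded below along a subsequence. Take the integrands in \eqref{Y1}, \eqref{Y2} and \eqref{Y3} for dyadic $R,\lambda,k',K,\gamma$, for a countable dense set of $\psi$, and for rational $\xi_0,\alpha$ with $\pi=1$ on $B(\xi_0,\alpha/2)$. Give them the weights
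\[
R^{-1.01},\qquad c(\pi,k')\lambda^{-0.8},\qquad c(\psi,\gamma)K ,
\]
with positive constants $c(\cdot)$ so small that the weighted right sides have a finite sum. Add all the weighted integrands of the first kind, and a slowly increasing finite number of the others. The sum has bounded integral. So there is a window with $E\in[E_1,E_2]$ and $\br{v,\psi_1}\ne0$, in which the sum is at most $C|\br{v,\psi_1}|^2$. Choose it, and normalize $v$ so that $|\br{v,\psi_1}|=1$.

Pass to a subsequence. Then $E$ converges to a positive limit, and $v$ converges weakly in $L^2_{\rm loc}$ to some $v_\infty\ne0$, with $\br{x}^{-0.51}v_\infty\in L^2$. The rescaled maps $u(0)$ converge weakly to a map $Q$, which is holomorphic since $\delta\to0$. By \eqref{abd} and \eqref{tbd}, $U(r)$ and $A(r)$ converge smoothly for $r>0$, to a gauge for $Q$ as in Lemma \ref{lem:gauge}. Each point of $Z(0)$ either converges, or tends to infinity in a limiting direction. Let $Z_\infty\ni0$ be the set of finite limits.

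By the choice of weights, the pairing in \eqref{Y3} is $O(K^{-1/2})$ in the limit. Since $Q$ is smooth, we may let $K\to\infty$. This gives
\[
(D_+D_-+E)v_\infty=0\quad\text{on }\R^2\setminus Z_\infty .
\]

Let $\xi$ be a point of the circle $|\xi|^2=E$ which is not parallel to any limiting direction. Choose $k'$ and $\Pi$ so that the symbol of $\Pi L_{k'}$ is non-zero at $\xi$, and $\alpha$ is small. Then the escaping points do not affect the minimum defining $\Gamma^\pm$ on compact sets. So in the limit $\Gamma^\pm(x)$ is comparable to $|x|$ for large $x$ with $\pm x\cdot\be\ge0$. It follows that
\[
\int_{|x|\sim\lambda}|\Pi L_{k'}v_\infty|^2\les\lambda^{0.8}.
\]
Thus $\hat v_\infty\in H^{-0.45}$ near $\xi$. Lemma \ref{lem:rellich} gives $v_\infty=0$, a contradiction. This proves \eqref{vanish}.

For a kernel $\psi(t,x)$ with mean zero, put $\psi_k=k^4\psi(k^2t,kx)$ and
\[
\mathcal N_R(\psi)^2=\sum_kk^2\nm{\one_{k\rho\le R}\,\psi_k*f}_2^2 .
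\]
Split $\psi$ into mean zero pieces supported in dyadic cylinders, and use \eqref{parosc}. This gives
\begin{equation}\label{N1}
\mathcal N_R(\psi)\les R^{1/2}\sup\br{(t,x)}^{20}|\psi| .
\end{equation}
Moreover, for each fixed $R$,
\begin{equation}\label{N2}
\mathcal N_R(\kappa'\otimes\psi_1)=o(1)\qquad\text{if }\hat\kappa'\in C_c^\infty(0,\infty),\ \psi_1\in C_c(\R^2).
\end{equation}
To see this, write $\kappa'=\kappa''*\kappa$ with $\hat\kappa''\in C_c^\infty(0,\infty)$, and take $R_0=R$. Replacing $\kappa$ by $\kappa'$ changes $v$ into $\hat\kappa''(E)v$. The error comes from commuting $\kappa''$ with $\zeta(t/J)$, and is $O(1/J)$ in the norm of \eqref{Y1}. Now use Plancherel's theorem, and \eqref{vanish} for the translates of $\psi_1$.

\step{Step 4: coercivity.}
Take a Daubechies scaling function and wavelet of high regularity \cite{Da}. Their tensor products give finitely many compactly supported kernels $\psi^l$, each a product of a function of $t$ and a function of $x$, with mean zero and
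\[
\sum_{k,l}|\widehat{\psi^l_k}|^2=1 .
\]
Fix a large $R$. Let $\tilde\chi_k=\tilde\chi(k\rho/R)$, where $0\le\tilde\chi\le1$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. With $\tilde\psi(t,x)=\psi(-t,-x)$, put
\[
F_k^l=\psi_k^l*f,\qquad\phi=\sum_{k,l}\tilde\psi_k^l*(\tilde\chi_k^2F_k^l),\qquad f'=f-\phi .
\]
Norms are now taken over $\R\times\R^2$, and $A_\beta,b,\mu$ are set equal to $0$ outside $I$.

Let $y_k=k\sum_l\nm{\tilde\chi_kF_k^l}_2$, so that $\sum y_k^2\les R$ by \eqref{N1}. Then $|\phi|\les\sum_kky_k\one_{k\rho\les R}$, and Cauchy--Schwarz gives $\nm{\phi}_{L^\infty L^2}\les_R1$. By \eqref{N1} also $\nm{\nabla\phi}_2\les_R1$, and hence $\nm{\phi}_4\les_R1$. The $k$-th term of $f'$ is supported in $k\rho\ge R/2$. So Cauchy--Schwarz and \eqref{N1} give
\[
\nm{f'/\rho}_2^2\les R^{-1/2}\sum_{k,l}k^2\iint_{k\rho\ge R}(k\rho)^{-3/2}|F_k^l|^2\les R^{-1}.
\]
Since $\mu\les\rho^{-1}+g$, we conclude that
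\begin{equation}\label{fprime}
\nm{f'/\rho}_2+\nm{\mu f'}_2\les R^{-1/2}+o(1).
\end{equation}

We next show that
\begin{equation}\label{time}
\Re\br{i\pd_tf,\phi}=\sum_{k,l}\Re\br{i\pd_tF_k^l,\tilde\chi_k^2F_k^l}\le o(1).
\end{equation}
For small $\gamma$, split the time factor of $\psi^l$ smoothly into three parts, with frequencies in
\[
\gamma\le E\le2/\gamma,\qquad|E|\ge1/\gamma,\qquad-2/\gamma\le E\le2\gamma .
\]
Terms containing the first part are $o(1)$, by \eqref{N2}. Terms containing the second tend to $0$ with $\gamma$, uniformly along the sequence, by \eqref{N1}. (Here we remove the second part first, so that it is paired with kernels bounded independently of $\gamma$.)

On the third part, $i\pd_t=k^2(3\gamma-B_k^2)$, where $B_k$ is a multiplier in $E/k^2$ with a real $C_c^\infty$ symbol. We have $|\tilde\chi_k(t)-\tilde\chi_k(t')|\les\delta^{1/4}k|t-t'|^{1/2}$, so the commutator of $B_k$ with $\tilde\chi_k^2$ contributes $o(1)$. The same applies to the frequency cutoff itself. So this part contributes at most $C\gamma R+o(1)$. Letting $\gamma\to0$ proves \eqref{time}.

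Let $\mathcal D^2=\sum\nm{\tilde\chi_k\nabla F_k^l}_2^2$. By \eqref{N1}, $\sum\nm{F_k^l\nabla\tilde\chi_k}_2^2\les R^{-1}$. The synthesis operator of the $\psi^l_k$ has norm one, so
\[
\Re\br{-\Delta f,\phi}\ge\mathcal D^2-CR^{-1/2}\mathcal D,\qquad\nm{\nabla\phi}_2\le\mathcal D+CR^{-1/2}.
\]
Together with \eqref{time}, this gives
\[
\nm{\nabla\phi}_2^2\le\Re\br{(-i\pd_t-\Delta)f,\phi}+CR^{-1/2}(1+\nm{\nabla\phi}_2)+o(1).
\]
By \eqref{weq},
\[
(-i\pd_t-\Delta)f=\mathcal Bf+iA_tf-G_3,\qquad\mathcal B=2A\cdot\nabla+\dv A+A_jA_j-b .
\]
By \eqref{seq}, $A_t$ and $G_3$ contribute $o(1)$. The operator $\mathcal B$ is symmetric, and
\[
|\mathcal B\phi|\les\mu|\nabla\phi|+\big((\rho^{-1}+g)\mu+h\big)|\phi| .
\]
So \eqref{fprime} controls $\br{\mathcal Bf',\phi}$. On the other hand,
\[
\nm{\nabla\phi}_2^2-\br{\mathcal B\phi,\phi}=\nm{D\phi}_2^2+\iint b|\phi|^2 .
\]
Since $2b=|\nabla u|^2-|p|^2$ and $\nm{p}_4=o(1)$ on $I$, we arrive at
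\[
\nm{D\phi}_2^2+\int_I\!\int|\nabla u|^2|\phi|^2\les(R^{-1/2}+o(1))\big(1+\nm{\nabla\phi}_2+\nm{\mu\phi}_2\big).
\]
We have $|\nabla|\phi||\le|D\phi|$ and $|A|\les\mu$. By Lemma \ref{lem:hardy}, the left side controls $\nm{\nabla\phi}_2^2+\nm{\mu\phi}_2^2$. With \eqref{fprime}, the splitting $f=\phi+f'$ gives
\[
1=\nm{f}_L\les R^{-1/4}+o(1).
\]
This is false for large $R$, and Proposition \ref{prop:led} is proved.\qed

\section{Technical lemmas}\label{sec:lemmas}

\subsection{Two inequalities}

\begin{lemma}\label{lem:flux}
There is an absolute $c_0\in(0,1/4)$ with the following property. Let $\hat v(t)$ be supported in $B(k\xi_0,\alpha k)$, where $\frac12\le|\xi_0|\le2$, and let $\be=\xi_0/|\xi_0|$. Suppose that on $I$
\[
(i\pd_t+\Delta+2A'\cdot\nabla+\dv A')v=G,
\]
with $A'$ real skew-symmetric and $|A'|\le\alpha k$. Let $\Theta\ge0$ be bounded and Lipschitz, with $\be\cdot\nabla\Theta$ of one sign. Assume that $\Theta'=|\be\cdot\nabla\Theta|$ satisfies
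\[
\Theta'(t,x)\le10\br{\alpha k(x-y)}^2\Theta'(t,y),\qquad\alpha|\nabla\Theta|\le c_0\Theta',\qquad|\pd_t\Theta|\le c_0k\Theta'+\Theta_0(t).
\]
Then
\[
k\iint\Theta'|v|^2\les\iint\Theta|v||G|+\sum_{t\in\pd I}\int\Theta|v|^2dx+\nm{\Theta_0}_{L^1}\nm{v}_{L^\infty L^2}^2 .
\]
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{mass}
\pd_t|v|^2+2\dv\Im\big(\bar v\cdot(\nabla+A')v\big)=2\Im(\bar v\cdot G).
\end{equation}
The function $(\nabla-ik\xi_0)v$ is $\alpha k$ times the convolution of $v$ with a rapidly decreasing kernel at scale $1/(\alpha k)$. By the first assumption on $\Theta'$,
\[
\int\Theta'|(\nabla+A'-ik\xi_0)v|^2\le C\alpha^2k^2\int\Theta'|v|^2,
\]
with $C$ absolute. Multiply \eqref{mass} by $\Theta$ and integrate. The main term is $\pm2k|\xi_0|\iint\Theta'|v|^2$. The rest of the current, and the term $c_0k\Theta'$, contribute at most $Cc_0k\iint\Theta'|v|^2$.
\end{proof}

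\begin{lemma}\label{lem:hardy}
For $\phi\in H^1(\R^2)$, at each time, $\nm{\mu\phi}_{L^2}\les\nm{|\nabla u|\phi}_{L^2}+\nm{\nabla|\phi|}_{L^2}$.
\end{lemma}

\begin{proof}
We may assume $\phi\ge0$. Let $B\ni x$ be a ball of radius $r$, and let $\phi_B$ be the mean of $\phi$ on it. For $y\in B$,
\[
\phi(x)\le\phi(y)+|\phi(x)-\phi_B|+|\phi_B-\phi(y)| .
\]
The second term, and the $L^6$ mean of the third, are $O(rM_{3/2}\nabla\phi(x))$. The $L^2$ mean of $|\nabla u|$ on $B$ is $O(1/r)$. Multiply by $|\nabla u(y)|$ and take the $L^{3/2}$ mean. This gives $\mu\phi\les M_{3/2}(|\nabla u|\phi)+M_{3/2}\nabla\phi$, and $M_{3/2}$ is bounded on $L^2$.
\end{proof}

\subsection{A Rellich type theorem}

We use two classical facts, for $E>0$.
\begin{itemize}
\item If $F\in H^\sigma(\R^2)$, $\sigma>1/2$, has zero trace on $|\xi|^2=E$, then $F/(|\xi|^2-E)\in H^{\sigma-1}$ \cite[Theorem 3.2]{Ag}.
\item Suppose that outside a ball $|\Delta v+Ev|\le C|x|^{-1}(|v|+|\nabla v|)$, and $|x|^\sigma(|v|+|\nabla v|)\in L^2$ for all $\sigma$. Then $v=0$ there \cite[Theorem 17.2.8]{Ho}.
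\end{itemize}

\begin{lemma}\label{lem:rellich}
Let $Q$ be holomorphic, possibly constant, with a gauge $U,A$ as in Lemma \ref{lem:gauge}. Let $\br{x}^{-0.51}v\in L^2$, and $(D_+D_-+E)v=0$ outside a finite set. Suppose $\hat v\in H^{-0.45}$ near all but finitely many points of the circle $|\xi|^2=E$. Then $v=0$.
\end{lemma}

\begin{proof}
Since $Q$ is rational, $|\nabla Q|\les_Q\br{x}^{-2}$ and $|\Delta Q|\les_Q\br{x}^{-4}$. By \eqref{abd}, $\nabla^ja$ is $O(r^{2-j}\br{x}^{-6})$ for $r\le\br{x}/2$, and $O(r^{-5/3-j})$ for larger $r$. Hence $|A|+|\nabla A|\les_Q\br{x}^{-3/2}$.

Let $v'$ be $v$ cut off smoothly to the exterior of a large ball. By local elliptic estimates, $G=(\Delta+E)v'$ satisfies
\[
\hat G=(E-|\xi|^2)\hat v'\in H^{0.99}.
\]
Consider an arc near which $\hat v'\in H^{-0.45}$. A bump function adapted to the $\gamma$-neighborhood of the arc tends to $0$ in $H^{0.45}$ as $\gamma\to0$. Testing $\hat G$ with $\gamma^{-1}$ times such bumps shows that its trace vanishes on the arc. So the trace vanishes almost everywhere on the circle, and $\hat G/(E-|\xi|^2)\in H^{-0.01}$.

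The difference between this quotient and $\hat v'$ is supported on the circle. It vanishes near each arc as above, again because the bumps tend to $0$. So it has finite support. As it lies in $H^{-0.51}(\R^2)$, it is zero. Thus $\br{x}^{-0.01}v'\in L^2$, and then $\hat G\in H^{1.49}$. Each repetition gains half a power of $\br{x}$. So $v'$ and $\nabla v'$ decay faster than any power, in $L^2$.

Finally, $Uv$ solves the same equation for the connection $\pd+\Omega[Q]$. This connection preserves the three eigenlines of $Q\times$ in $\C^3$. Near infinity the system therefore splits into scalar equations with coefficients $O(|x|^{-2})$. So $v=0$ near infinity. The coefficients of the system are analytic, and the complement of a finite set is connected. Hence $v=0$.
\end{proof}

\subsection{Extraction of bubbles}

A \emph{frame} is a sequence $(x_n,r_n)$ of points and scales. It acts on maps by $u_n\mapsto u_n(x_n+r_n\cdot)$, and on gradients by the corresponding isometries of $L^2$. Two frames are \emph{orthogonal} if $r_n/r_n'+r_n'/r_n+|x_n-x_n'|/r_n\to\infty$.

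\begin{lemma}\label{lem:bubbles}
Let $u_n:\R^2\to\Sp^2$ have bounded energy, and let $p_n=p[u_n]$. Assume one of the following.
\begin{itemize}
\item[(i)] $u_n\to u_*$ in $L^2_{\rm loc}$, and $p_n\to p[u_*]$ in $L^2$. In this case put $v_n=u_*$.
\item[(ii)] $v_n$ is bounded in $\dot H^1$, $\Delta v_n-\pd_1p_n+\pd_2(u_n\times p_n)\to0$ in $\dot H^{-1}$, and $p_n,\nabla v_n\rightharpoonup0$ in every frame.
\end{itemize}
Then along a subsequence there are finitely many pairwise orthogonal frames, and non-constant holomorphic maps $Q^j$, such that
\[
y_n:=u_n-v_n-\sum_jQ^j\big((\cdot-x_n^j)/r_n^j\big)\to0\quad\text{in }\dot H^1,
\]
and $\sE(u_n)=\sE(v_n)+4\pi\sum_j\deg Q^j+o(1)$. In case (i) the frames are orthogonal to $(0,1)$.
\end{lemma}

\begin{proof}
Start with no bubbles. If $\nm{y_n}_{BMO}\not\to0$, then by Rellich's compactness theorem $\nabla y_n$ has a non-zero weak limit in some frame, along a subsequence. This frame is orthogonal to those already chosen, and to $(0,1)$ in case (i), because $\nabla y_n\rightharpoonup0$ in them. So the limit is $\nabla Q$, where $Q$ is the weak limit of $u_n$ in the new frame. As $p_n\rightharpoonup0$ there, $Q$ is holomorphic. Add it to the list. The energies decouple, and each is at least $4\pi$. So the process stops, and then $\nm{y_n}_{BMO}\to0$.

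By \eqref{id}, $\Delta y_n$ is $o(1)$ in $\dot H^{-1}$, plus a finite sum of terms $\pm2\pd_1v\times\pd_2v$ with $v$ bounded in $\dot H^1$. These terms are bounded in the Hardy space $\mathcal H^1$ \cite{CLMS}. Testing with $y_n$ gives $\nm{y_n}_{\dot H^1}^2\les\nm{y_n}_{BMO}+o(1)$.
\end{proof}

\end{document}
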